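# Rigidity of minimizers for phase transitions of arbitrary order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Savin's theorem, the De Giorgi conjecture for minimizers, for double-well energies of any real order $r\ge1$, scalar or vector-valued. If the one-dimensional optimal profile is unique and nondegenerate, every bounded entire minimizer in $\mathbb R^n$, $n\le7$, is one-dimensional. We verify this hypothesis for generic scalar potentials at every order, and for $\Delta^2u-\beta\Delta u=u-u^3$ for every $\beta\ge0$. The rigidity proof uses no maximum principle and no monotonicity formula for the equation.

## 1. Introduction

Let $n\ge2$, $r\ge1$, $\beta\ge0$, and
$$A=(-\Delta)^r-\beta\Delta,\qquad E(u)=\tfrac12\langle Au,u\rangle+\int_{\mathbb R^n}W(u).$$
For $r=k+s$ with $0<s<1$ and $\beta=0$, the first term is a multiple of the squared Gagliardo $s$-seminorm of $\nabla^ku$. Thus $E$ is the $n$-dimensional form of the energy of Solci [23], at the scale of the transition layer.

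We allow $u$ to take values in $\mathbb R^p$, $p\geq1$. We write $\pm1$ for the wells $(\pm1,0,\dots,0)$, $u^1$ for the first component, and $u^2$ for $|u|^2$. Throughout, $W$ is smooth and
$$W(\pm1)=0,\qquad W(z)\ge c\min(|z-1|^2,|z+1|^2),\quad c>0.\tag{1.1}$$
A **minimizer** is a bounded $u:\mathbb R^n\to\mathbb R^p$ such that
$$\mathcal D(u;\phi):=\int\Big(uA\phi+\tfrac12\phi A\phi+W(u+\phi)-W(u)\Big)\ge0\quad\text{for all }\phi\in C_c^\infty .$$

Let $F$ be the same energy on $\mathbb R$. Let $m$ be its minimum over the class $X$ of finite-energy functions with $v'\in H^{r-1}$ and $v(\pm\infty)=\pm1$. A function attaining $m$ is an **optimal profile**. Our hypothesis is purely one-dimensional:

**(U)** The optimal profile $q$ is unique up to translation, and the $L^2(\mathbb R)$-kernel of $\mathcal L=A+W''(q)$ is $\mathbb Rq'$.

### Previous results

The Γ-limit of the rescaled energies is a multiple of the perimeter. This was proved by Fonseca–Mantegazza [11] and Brusca–Donati–Solci [6] for integer orders, by Solci [23] for fractional orders on the line, and by Braides–Picerni [5] for fractional orders in all dimensions. The last paper also shows that minimizers of the *periodic cell problem* are one-dimensional. These results do not decide whether actual minimizers follow the optimal profile across the interface. That question requires the classification of entire minimizers.

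For $r=p=1$, uniform convergence of interfaces is due to Caffarelli–Córdoba [8], and the classification for $n\le7$ to Savin [20]; see also Wang [25]. The classification fails for $n\ge8$ [14]. Savin [21] treated $1/2<r<1$. These proofs use the maximum principle. The recent classification of stable solutions in [16] also concerns the scalar second-order equation.

For $r>1$, I know of no classification of minimizers in any dimension $n\ge2$. For
$$\Delta^2u-\beta\Delta u=u-u^3,\tag{1.2}$$
Bonheure–Hamel [4] proved one-dimensional symmetry when $\beta\ge\sqrt8$, $\|u\|_\infty<\sqrt5$, and $u\to\pm1$ *uniformly* as $x_n\to\pm\infty$. In this range of $\beta$ the profile is unique [24]. For $\beta<\sqrt8$ it oscillates, and there are infinitely many other heteroclinics [17].

For second-order systems without a comparison principle, density estimates are due to Alikakos–Fusco [3], and rigidity of two-phase minimizers for $n=2$ to Sandier–Sternberg [19].

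### New results

Write $\sigma_\Omega$ for the function equal to $1$ on $\Omega$ and $-1$ elsewhere. The boundary $\partial\Omega$ means the support of the perimeter measure.

**Theorem A.** Let $u_k$ be uniformly bounded minimizers and let $R_k\to\infty$. A subsequence of $u_k(R_k\,\cdot)$ converges in $L^1_{\rm loc}$ to $\sigma_\Omega$, where $\Omega$ minimizes perimeter in $\mathbb R^n$. The convergence is locally uniform off $\partial\Omega$.

**Theorem B.** Assume (U), and let $u$ be a minimizer. Suppose that $n\le7$, or that some blow-down limit of $u$ is a half-space. Then $u\equiv\pm1$, or $u(x)=q(\nu\cdot x-a)$ with $|\nu|=1$ and $a\in\mathbb R$.

Let $\mathcal P$ be the Fréchet space of smooth functions on $\mathbb R$ supported in $[-\frac12,\frac12]$.

**Theorem C.** Let $p=1$.

1. (U) holds for $r=2$, $W=\frac14(1-u^2)^2$, and every $\beta\ge0$.
2. For every $r>1$, $\beta\ge0$ and $W$, there are arbitrarily small $P\in\mathcal P$ such that $W+P$ satisfies (U).
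3. (U) persists under small changes of $r\ge1$ and small perturbations of $W$ in $\mathcal P$.

Hence, for $n\le7$, **all minimizers of (1.2) are one-dimensional for every $\beta\ge0$, and the same holds at every real order $r>1$ for an open dense set of scalar potentials.** The quartic potential is also covered for $r$ near $2$, and for $r\ge 1$ near $1$, since (U) is classical when $r=p=1$. Taking $r=1$ in Theorem B gives Savin's theorem for two-well systems satisfying (U).

We also obtain the De Giorgi conjecture of Bonheure–Hamel [4] under Savin's limit assumption.

**Corollary D.** Let $\beta\ge\sqrt8$ and $n\le8$. If $u$ solves (1.2), $\partial_nu>0$, and $u\to\pm1$ pointwise as $x_n\to\pm\infty$, then $u$ is one-dimensional.

Theorem B needs some hypothesis on the profile: systems with two optimal profiles can have non-planar minimizers in $\mathbb R^2$ [1, 22]. I do not prove (U) for the quartic potential at all orders, nor the sharpness of $n\le7$ when $r>1$.

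The proof follows De Giorgi's scheme of excess decay, as do [9, 25], with a Caccioppoli inequality obtained by comparison in the spirit of Evans [10]. We split the Fourier symbol into normal and tangential parts, as in the cell problem of [5]. Hypothesis (U) makes this splitting coercive, and this replaces the maximum principle.

## 2. Preliminaries

Put $d=n-1$, $x=(y,t)\in\mathbb R^d\times\mathbb R$, $\nabla'=\nabla_y$, and write $\xi=(\xi',\tau)$ for the frequency. Set
$$Q_R=\{|y|<R,\ |t|<R\},\qquad \omega_R(x)=(1+|x|/R)^{-n-2},\qquad \Phi(z)=\sqrt{1+|z|^2}-1 .$$
The function $\Phi$ is convex and comparable to $\min(|z|^2,|z|)$. Constants may depend on $n$, $A$, $W$, a bound for $|u|$, and orders of differentiation.

Fix a smooth function $S(z)\in[-1,1]$ of $z^1$ that equals $\operatorname{sgn}z^1$ for $|z^1|\ge\frac12$. By (1.1),
$$|z-S(z)|^2+|S'(z)|\le CW(z).\tag{2.1}$$
Let $\Lambda$ have symbol $(|\xi|^{2r-2}+\beta)^{1/2}$. The energy density is $\frac12|\Lambda\nabla v|^2+W(v)$.

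We use four standard facts.

**(F1) Tails.** Off the origin, the kernel of $A$ is $c|x|^{-n-\kappa}$ for some $\kappa>2$. Here $\kappa=2r$ if $r\notin\mathbb N$, and $c=0$ otherwise. So $|\langle Af,g\rangle|\le CD^{-\kappa}\|f\|_2\|g\|_2$ if the supports are at distance $D$. If $x\in Q_{20R}$, $R\geq1$, and $f$ vanishes within distance $R/10$ of $x$, then
$$|\nabla^jAf(x)|\le CR^{-\kappa-n/2}\Big(\int f^2\omega_R\Big)^{1/2}.$$

**(F2) Resolvent.** The kernel $G$ of $(A+1)^{-1}$ satisfies $\mathcal G:=|G|+|\nabla G|\in L^1$, and $\mathcal G\le C|x|^{-n-2}$ for $|x|\ge1$. This follows by dyadic decomposition of the symbol. A minimizer solves $u=G*(u-W'(u))$, so all its derivatives are bounded.

**(F3) Commutators.** Let $\eta$ be a test function of some or all of the variables, and let $\eta_R=\eta(\cdot/R)$, $R\geq 1$. Suppose $|a(\xi+k)-a(\xi)|\le C|k|^\gamma\langle k\rangle^N\langle\xi\rangle^s$ for $k$ dual to those variables. Fourier expansion of $\eta$ gives
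$$\|[a(D),\eta_R]f\|_{H^{s'}}\le CR^{-\gamma}\|f\|_{H^{s'+s}}.$$

**(F4) Localization.** If $\zeta$ and its derivatives are bounded, multiplication by $\zeta$ is bounded on every $H^s$. Splitting $w$ into low and high frequencies gives
$$\|\zeta w\|_{H^r}\le C\|w\|_{L^2(\operatorname{supp}\zeta)}+C\|\nabla w\|_{H^{r-1}}.$$
Apply this separately in $y$ and in $t$. If $Y$ is the projection of $\operatorname{supp}\zeta$ to $\mathbb R^d$, we obtain
$$\|\zeta w\|_{H^r}^2\le C\int_{\operatorname{supp}\zeta}w^2+C\|\nabla'w\|_{H^{r-1}}^2+C\int_Y\|\partial_tw(y,\cdot)\|^2_{H^{r-1}}dy .$$

**Lemma 2.1.** Let $\phi$ be the difference of two bounded solutions of $Au+W'(u)=0$. For $R\ge2$ and $\varpi=\omega_R$ or $\varpi=(1+|t|)\omega_R$,
$$\int|\nabla^j\phi|^2\varpi\le C\int\phi^2\varpi .$$

*Proof.* First, $\mathcal G*\varpi\le C\varpi$. Indeed, for $|z|\le(R+|x|)/2$ we have $\varpi(x-z)\le C(1+|z|)\varpi(x)$. For the other $z$, use $\mathcal G(z)\le CR^{-n-2}\omega_R(x)$ and $\int\varpi\le CR^{n+1}$.

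Next, $\phi=G*(V\phi)$, where $V$ and its derivatives are bounded. Hence $|\nabla^{j+1}\phi|^2\le C\sum_{i\le j}\mathcal G*|\nabla^i\phi|^2$, and induction concludes. ∎

**Lemma 2.2.** In any dimension, if $\nabla v\in H^{r-1}$ then $\|\nabla v\|_{H^{r-1}}^2\le CE(v)$. The constant is locally uniform in $r$.

*Proof.* Let $\sigma=\pm1$ be the sign of $v^1$, so $\|v-\sigma\|_2^2\le CE(v)$. Write $\delta_zf=f(\cdot+z)-f$, and let $N\ge r$ be a power of $2$. The binomial coefficients $\binom Nj$ with $0<j<N$ are even. Reducing $(1+\sigma)/2$ modulo $2$ therefore gives $|\delta_{Nz}\sigma|\le|\delta_z^N\sigma|$. For $|z|\le1$ it follows that
$$\|\delta_{Nz}v\|_2^2\le C\|\delta_z^Nv\|_2^2+CE(v)\le CE(v).$$
This controls the frequencies $|\xi|\le1$ of $\nabla v$. The energy controls the others. ∎

**Lemma 2.3.**

(a) If $F(v_k)\le C$, $R_k\to\infty$ and $v_k(R_k\cdot)\to\sigma$ in $L^1_{\rm loc}(\mathbb R)$, then $\sigma$ is a step function, and for $\eta\in C_c^\infty$,
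$$\liminf\int\eta_{R_k}^2\big(\tfrac12|\Lambda v_k'|^2+W(v_k)\big)\ge m\sum_{\text{jumps of }\sigma}\eta^2 .$$

(b) Every minimizing sequence in $X$ has a subsequence such that, after translations, $v_k-q\to0$ in $H^r$ for an optimal profile $q$.

(c) Optimal profiles satisfy $q'\in H^\infty$ and $tq'\in L^2$.

*Proof.* By Lemma 2.2, the $v_k$ are uniformly bounded and uniformly Hölder continuous. Each point with $|v_k^1|\le\frac12$ therefore has a fixed amount of potential energy near it. Along a subsequence, these points lie in finitely many intervals $[t_k^i-C,t_k^i+C]$ whose mutual distances diverge. We may assume that $v_k(\cdot+t_k^i)$ converges locally uniformly, with derivatives converging weakly in $H^{r-1}$.

If $v_k^1$ has opposite signs on the two sides of an interval, the limit or its reflection belongs to $X$ and has energy at least $m$. Each jump of $\sigma$ is the limit of $t_k^i/R_k$ for such an interval. Lower semicontinuity gives (a).

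In (b), some interval has a limit $q\in X$. Then $q$ is optimal and no energy is lost. So there is no other interval, $\Lambda v_k'\to\Lambda q'$ in $L^2$, and $W(v_k)\to W(q)$ in $L^1$. By (1.1), also $v_k-q\to0$ in $L^2$.

For (c), the equation $\mathcal Lq'=0$ gives $q'\in H^\infty$. Take $\eta\in C_c^\infty$ with $\eta(t)=t$ near $0$, and put $f=R\eta_Rq'$. By (F3), $\|\mathcal Lf\|_2\le C$. Since $W''(q)\ge c>0$ outside a compact interval, $c\|f\|_2^2\le C\|f\|_2+C$. Let $R\to\infty$. ∎

Write $q_a=q(\cdot-a)$. Integration by parts and (c) give $\int|q^{(j)}|^2\langle t\rangle<\infty$ for $j\ge1$. Consequently, for $j\geq0$,
$$\|q_a-q\|_{H^j}^2\le C\Phi(a),\qquad\int|\partial_t^j(q_a-q)|^2(1+|t|)\,dt\le Ca^2.\tag{2.2}$$
For the second bound, use the first on $|t|\le2|a|+1$ and the fundamental theorem of calculus elsewhere.

We need the following form of Γ-convergence; compare [5].

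**Lemma 2.4.** Let $\Omega$ be bounded and of finite perimeter, and let $R_k\to\infty$. If $v_k+1\in C_c^\infty$ and $v_k(R_k\cdot)\to\sigma_\Omega$ in $L^1_{\rm loc}$, then
$$\liminf R_k^{-d}E(v_k)\ge m\operatorname{Per}\Omega.$$
For every $\delta>0$ there is such a sequence, bounded in each $C^j$, with $\limsup R_k^{-d}E(v_k)\le(m+\delta)\operatorname{Per}\Omega$.

*Proof.* We may assume $E(v_k)\le CR_k^d$. For a unit vector $\nu$, let $\Lambda_\nu$ have symbol $(|\xi\cdot\nu|^{2r-2}+\beta)^{1/2}$. Let $\mu$ be a limit of the rescaled energy measures. Define $\mu_\nu$ in the same way, with $\Lambda_\nu\partial_\nu v_k$ in place of $\Lambda\nabla v_k$.

Plancherel's theorem gives $\|\Lambda(\eta_{R_k}\nabla v_k)\|_2\ge\|\Lambda_\nu(\eta_{R_k}\partial_\nu v_k)\|_2$. By (F3) and Lemma 2.2, commuting the cutoff costs $o(R_k^{d/2})$. Thus $\mu\ge\mu_\nu$. Lemma 2.3(a), slicing and Fatou's lemma give $\mu_\nu\ge m|\nu\cdot D1_\Omega|$. The supremum over a countable dense set of $\nu$ gives $\mu\ge m|D1_\Omega|$.

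For the upper bound, choose a smooth $\bar q\in X$, constant near $\pm\infty$, with $F(\bar q)\le m+\delta$. If $\Omega$ is smooth, let $v_k$ be $\bar q$ composed with the signed distance to $\partial(R_k\Omega)$. The integrand $\frac12\nabla v_k\cdot\Lambda^2\nabla v_k+W(v_k)$ is supported in a layer of fixed width. There it converges uniformly to its one-dimensional counterpart, which gives the bound. General $\Omega$ follow by approximation and a diagonal argument. ∎

## 3. Gluing and the proof of Theorem A

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\chi_j(x)=\chi(|y|-j)\chi(|t|-j)$. The norm of $H^r(\Sigma)$ is the infimum of the norms of all extensions.

**Lemma 3.1.** Let $u$ be a minimizer, let $V$ be smooth with $|V|\le C$, and put $w=u-V$. Let $10\le L\le\rho$ and $\Sigma=Q_{\rho+3L}\setminus Q_\rho$. For some integer $j\in[\rho+L,\rho+2L-1]$,
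$$\mathcal D(V;\chi_jw)\le\frac CL\|w\|^2_{H^r(\Sigma)}+\frac{C_{\rho/L}}{\rho^2}\int w^2\omega_\rho .$$

*Proof.* Adding $\mathcal D(u;-\chi_jw)\ge0$ gives
$$\mathcal D(V;\chi_jw)\le-\langle A(\chi_jw),(1-\chi_j)w\rangle+C\int\chi_j(1-\chi_j)w^2 .$$
The last terms have sum over $j$ at most $C\int_\Sigma w^2$.

Let $f=\zeta w$, where the cutoff $\zeta$ is supported in $\Sigma$ and equals $1$ on $Q_{\rho+3L-2}\setminus Q_{\rho+2}$. Replacing $w$ by $f$ in the first term changes only interactions between a point of $Q_{4\rho}$ and a point at distance at least $L/2$ from it. By (F1), this costs at most $C_{\rho/L}\rho^{-2}\int w^2\omega_\rho$.

Put $f_i=(\chi_{i+1}-\chi_i)f$. By (F4), $\|\sum\pm f_i\|_{H^r}\le C\|f\|_{H^r}$ for every choice of signs. Averaging over the signs gives $\sum\|f_i\|_{H^r}^2\le C\|f\|_{H^r}^2$. Since $\kappa>2$,
$$\sum_j|\langle A(\chi_jf),(1-\chi_j)f\rangle|\le\sum_{i<l}(l-i)|\langle Af_i,f_l\rangle|\le C\sum_{i<l}(l-i)^{1-\kappa}\|f_i\|_{H^r}\|f_l\|_{H^r}\le C\|f\|_{H^r}^2 .$$
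Average over $j$. ∎

*Proof of Theorem A.* We drop the index $k$ and apply Lemma 3.1 three times with $\rho=L$.

**Compactness.** Taking $V=-1$ gives $\int_{Q_\rho}W(u)\le C\rho^d$ for $\rho\geq 10$. By (2.1) and BV compactness, $u(R\,\cdot)\to\sigma_\Omega$ along a subsequence, with $\Omega$ of locally finite perimeter.

**Minimality.** After scaling, let $\Omega'$ be a competitor with $\Omega'\triangle\Omega\Subset Q_{1/2}$. Let $V$ be the recovery sequence of Lemma 2.4 for $\Omega'\cap Q_5$, and take $\rho=R$. The integral of $(u-V)^2$ over $Q_{5R}\setminus Q_{R/2}$ is $o(R^n)$. By interpolation with the derivative bounds, $\|u-V\|^2_{H^r(\Sigma)}=o(R^n)$. Hence
$$E(V+\chi_j(u-V))\le E(V)+o(R^d).$$
Lemma 2.4 gives $\operatorname{Per}(\Omega\cap Q_5)\le\operatorname{Per}(\Omega'\cap Q_5)$, as required.

**Uniform convergence.** Put $D(\rho)=\rho^{-n}\int(u-1)^2\omega_\rho$. Lemmas 3.1 and 2.1, with $V=1$, give $v=1+\chi_j(u-1)$ with $E(v)\le C\rho^dD(\rho)$. By (2.1), $\int|\nabla S(v)|\le CE(v)$. The Sobolev inequality for $1-S(v)$ then yields
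$$\int_{Q_\rho}(u-1)^2\le CE(v)+C|\{v^1\le-\tfrac12\}|\le CE(v)+CE(v)^{n/d}.$$
Outside $Q_\rho$ we have $\omega_{\theta\rho}\le C\theta^{n+2}\omega_\rho$ for $0<\theta<1$. Therefore
$$D(\theta\rho)\le C\big[\theta^{-n}(\rho^{-1}+D(\rho)^{1/d})+\theta^2\big]D(\rho).$$
So there are $\theta,\delta_0,\rho_0$ such that $D(\theta\rho)\le\frac12D(\rho)$ whenever $\rho\ge\rho_0$ and $D(\rho)\le\delta_0$.

Suppose $\sigma_\Omega=1$ near $x_0$ and $x_k\to x_0$. Centre $D$ at $Rx_k$. For small fixed $s$, we have $D(sR)\le Cs^2+o(1)\le\delta_0$. Iterating gives $D=o(1)$ at a radius in $[\theta\rho_0,\rho_0]$. The gradient bound then gives $u(Rx_k)\to1$. The other well is treated in the same way. ∎

## 4. A Caccioppoli inequality

Assume (U) in Sections 4 and 5. For $\ell(x)=\nu\cdot x-a$ with $|\nu|=1$, define the height excess
$$\mathbf H(R,\ell)=R^{-n-1}\int(u-q(\ell))^2(1+|\ell|)\,\omega_R .$$
By (2.2), the factor $1+|\ell|$ makes this quadratic in the displacement of the layer, even when the displacement exceeds the layer's width. In this section $u$ is a minimizer, $\ell=t$, $\mathbf H(R)=\mathbf H(R,t)$, and $R$ is large.

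The operator $\mathcal L\geq0$ has positive essential spectrum, so by (U) it is $H^r$-coercive on $(q')^\perp$. Lemma 2.3(b) and Taylor expansion about the $L^2$-nearest translate give $e_0>0$ such that
$$\min_a\|v-q_a\|^2_{H^r}\le C(F(v)-m)\qquad\text{if }v\in X,\ F(v)-m\le e_0.\tag{4.1}$$

For $v\in q(t)+H^\infty(\mathbb R^n)$, put
$$\mathcal E(v)=\mathcal D(q;v-q),\qquad e(y)=F(v(y,\cdot))-m\ge0.$$
By Plancherel's theorem,
$$\mathcal E(v)=\int e\,dy+\tfrac12\langle B\nabla'v,\nabla'v\rangle,\qquad B(\xi)=\beta+r\int_0^1(\tau^2+s|\xi'|^2)^{r-1}ds\ge c|\xi|^{2r-2}.\tag{4.2}$$
In particular, $q(t)$ is a minimizer.

**Competitors.** Fix a mollifier $\varphi\geq0$ supported in the unit ball of $\mathbb R^d$. For $g\in C_c^\infty(\mathbb R^d)$, set
$$U_g(y,t)=\int\varphi(y-y')\,q(t-g(y'))\,dy' .$$
The derivatives of $U_g$ are bounded independently of $g$. By (2.2), the squared $H^j(\mathbb R)$-norms of $U_g(y,\cdot)-q_{g(y)}$ and of each $y$-derivative of $U_g$ are at most $C\int_{|z|<1}\Phi(\delta_zg(y))\,dz$. Since $\Phi$ is convex and $q_a$ is critical for $F$,
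$$\mathcal E(U_g)+\|\nabla'U_g\|^2_{H^{r-1}}+\int\|U_g(y,\cdot)-q_{g(y)}\|^2_{H^r}dy\le C\int\Phi(\nabla g).\tag{4.3}$$
Again by (2.2),
$$\int|\nabla^j(U_g-q)|^2(1+|t|)\,dx\le C\int g^2.\tag{4.4}$$

Let $M_1$ be a common Lipschitz constant for all the functions $U_g+\chi_j(u-U_g)$. Call $v\in q+H^\infty$ **$R$-admissible** if it is $M_1$-Lipschitz and equals $u$ in $Q_R$. Let $\mathcal E_R$ be the infimum of $\mathcal E$ over such functions. Taking $g=0$ shows that $\mathcal E_R\le CR^n$.

**Slices.** Let $v$ be $4R$-admissible. For $|y|<4R$, define
$$h(y)=\tfrac12\int_{-4R}^{4R}(S(q)-S(u))\,dt,\qquad b(y)=\int_{-4R}^{4R}(u-q)^2(1+|t|)\,dt,\qquad\tilde e=e+R^{-2}b .$$
The function $h$ is the height of the layer. Note that $\int b\le CR^{n+1}\mathbf H(R)$. Call $y$ **regular** if $\tilde e(y)\le e_1$, where $e_1\le e_0$ is a small constant.

**Lemma 4.1.** We have
$$\|\nabla'v\|^2_{H^{r-1}}+\int_{|y|<4R}\Phi(\nabla h)\le C\mathcal E(v),\qquad h^2\le Cb.\tag{4.5}$$
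On regular slices, $\|v-q_h\|^2_{H^r(\mathbb R)}\le Ce$. On all slices with $|y|<4R$, and for every $\lambda\ge1$,
$$\|\partial_t(v-q_h)\|^2_{H^{r-1}(\mathbb R)}\le C\tilde e,\qquad\int_{-4R}^{4R}(u-q_h)^2dt\le C(\lambda\tilde e+b/\lambda).\tag{4.6}$$

*Proof.* Fix $z\in\mathbb R^d$ with $|z|\le1$, and put $\bar e=e(y)+e(y+z)+\int_0^1e(y+sz)\,ds$. By (2.1) and the Lipschitz bound, $\|\delta_zS(v)\|_{L^1(\mathbb R)}\le C(1+\bar e)$. Using (2.1) again, $\|\delta_zv\|^2_{L^2(\mathbb R)}\le C(1+\bar e)$.

If $\bar e\le e_0$, then by (4.1) the two slices are within $C\sqrt{\bar e}$ of translates $q_a,q_{a'}$ in $H^r$. The preceding bound forces $|a-a'|\le C$. In that range $\|q_a-q_{a'}\|_2\le C\|q_a-q_{a'}\|_{\dot H^{r-1}}$. So in all cases
$$\|\delta_zv\|^2_{L^2(\mathbb R)}\le C\bar e+C\|\delta_zv\|^2_{\dot H^{r-1}(\mathbb R)}.$$
Integrating in $y$ and using (4.2) gives $\|\delta_zv\|_2^2\le C\mathcal E(v)$. This controls the low frequencies of $\nabla'v$, and (4.2) controls the rest.

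The set $\{t:|v^1|\le\frac12\}$ has measure at most $C(1+e)$. Thus $|\nabla h|^2\le C(1+e)\|\nabla'v\|^2_{L^2(\mathbb R)}$, which implies $\Phi(\nabla h)\le Ce+C\|\nabla'v\|^2_{L^2(\mathbb R)}$.

Splitting the integral at $|t|=\sqrt b$ gives $\int_{-4R}^{4R}(u-q)^2\le C\sqrt b$. Outside a fixed interval, $|S(u)-S(q)|\le C(u-q)^2$. Hence $|h|\le C\sqrt b$, and (4.5) follows.

On a regular slice, take $a$ from (4.1). If $|a|>R$, then $b\ge cR^2$, which is excluded for small $e_1$. So $|a|\le R$, and
$$2|h-a|=\Big|\int_{-4R}^{4R}(S(q_a)-S(v))\,dt\Big|\le C\sqrt e,$$
because the integrand is supported within a fixed distance of $a$. This proves the claims on regular slices.

On the other slices $1\le C\tilde e$. There the two quantities in (4.6) are at most $C(1+e)$, by Lemma 2.2, and $C\sqrt b\le C(\lambda+b/\lambda)$, respectively. ∎

**Proposition 4.2.** For every large $R$ there is an $R$-admissible $v$ with
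$$\mathcal E(v)\le CR^d\mathbf H(R),\qquad\|v-q\|_2^2\le CR^{n+1}\mathbf H(R).$$
Moreover, $v=q$ for $|y|\ge2R$, and $v=q+\chi(|t|-j)(u-q)$ for $|y|<R$, with some $j\in[R,2R]$.

*Proof.* Let $v_0$ be any $4R$-admissible function, with slice quantities as above. Fix a large integer $K$, and put $L=R/(7K)$ and $\lambda=R/K^2$.

Divide $\{R<|y|<2R\}$ into $K$ annuli of equal width. On one of them, say $\{\rho-2L<|y|<\rho+5L\}$, the integral of $\Phi(\nabla h)$ is at most $C\mathcal E(v_0)/K$.

Let $g=\eta h$, where $\eta$ is supported in $\{\rho-L<|y|<\rho+4L\}$, equals $1$ for $\rho-L/2\le|y|\le\rho+7L/2$, and satisfies $0\le\eta\le1$ and $|\nabla\eta|\le C/L$. Then
$$\int\Phi(\nabla g)\le\frac CK\mathcal E(v_0)+C_KR^d\mathbf H(R),\qquad\int g^2\le CR^{n+1}\mathbf H(R).\tag{4.7}$$

We apply Lemma 3.1 with $V=U_g$ and $w=u-U_g$. By (4.4), $\int w^2\omega_R\le CR^{n+1}\mathbf H(R)$. Cover the shell $\Sigma$ by its side and its caps:
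$$\Sigma_1=\{\rho-2<|y|<\rho+3L+2,\ |t|<3R\},\qquad\Sigma_2=Q_{3R}\cap\{|t|>R/2\}.$$
Take a subordinate partition of unity $\zeta_1,\zeta_2$ on $\Sigma$ with bounded derivatives.

On $\Sigma_1$ we have $w=v_0-U_g$ and $g=h$. So (F4), (4.3) and Lemma 4.1 give
$$\|\zeta_1w\|_{H^r}^2\le C\int\Phi(\nabla g)+C\mathcal E(v_0)+C\int(\lambda\tilde e+b/\lambda)\le C\lambda\mathcal E(v_0)+C_KR^n\mathbf H(R).$$
On $\Sigma_2$ we have $1+|t|\ge R/2$. So Lemma 2.1 and (4.4) give $\|\zeta_2w\|^2_{H^r}\le CR^n\mathbf H(R)$.

Let $v=U_g+\chi_jw$, with $j$ from Lemma 3.1. Since $\lambda/L=7/K$, the bounds above together with (4.3) and (4.7) give
$$\mathcal E_R\le\mathcal E(v)=\mathcal E(U_g)+\mathcal D(U_g;\chi_jw)\le\frac CK\mathcal E(v_0)+C_KR^d\mathbf H(R).\tag{4.8}$$

Fix $K$ with $C/K\le4^{-n-1}$. Then $\mathcal E_R\le4^{-n-1}\mathcal E_{4R}+CR^d\mathbf H(R)$. We also have $(4R)^d\mathbf H(4R)\le4^nR^d\mathbf H(R)$ and $\mathcal E_R\le CR^n$. Iterating over the radii $4^iR$ gives $\mathcal E_R\le CR^d\mathbf H(R)$.

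Finally, take $v_0$ nearly optimal in (4.8), or $v_0=q$ if $u=q$. The resulting $v$ has the required energy. Its other properties follow from the construction and (4.4). ∎

## 5. Excess decay and the proof of Theorem B

**Proposition 5.1.** There are $\theta\in(0,1)$, $\epsilon_0>0$ and $R_0$ with the following property. If $u$ is a minimizer with $u^1(0)=0$, $R\ge R_0$ and $\mathbf H(R,\ell)\le\epsilon_0^2$, then
$$\mathbf H(\theta R,\ell')\le\tfrac12\mathbf H(R,\ell)\quad\text{for some }\ell'.$$

*Proof.* Consider any sequence of such minimizers with $R\to\infty$ and $0<\epsilon^2:=\mathbf H(R,\ell)\to0$. Arguing by contradiction, it suffices to find, along a subsequence, functions $\ell'$ such that
$$\mathbf H(\theta R,\ell')\le(C\theta+o(1))\epsilon^2\tag{5.1}$$
for each fixed $\theta$, with $C$ independent of $\theta$ and of the sequence.

Theorem A and $u^1(0)=0$ imply $\ell(0)=o(R)$. We may thus choose coordinates with $\ell=t$; this changes the weights by factors $1+o(1)$. Theorem A also gives $\delta\to0$ such that
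$$|u-\operatorname{sgn}t|\le\delta\quad\text{in }Q_{20R}\cap\{|t|\ge\delta R\}.\tag{5.2}$$
Take $v$ from Proposition 4.2 at radius $4R$. Then $\mathcal E(v)+\int\tilde e\le C\epsilon^2R^d$.

**Step 1: compactness of the height.** Put $f(y)=h(Ry)/(\epsilon R)$ for $|y|<1$. By (4.5), $\int f^2\le C$ and $\int\Phi(\epsilon\nabla f)\le C\epsilon^2$. So $\nabla f$ is the sum of a term bounded in $L^2$ and a term that is $O(\epsilon)$ in $L^1$.

Since $|f|\le C/\epsilon$, both $f$ and $f^2$ are bounded in $W^{1,1}$. Along a subsequence, therefore, $f\to f_\infty$ strongly in $L^2$, with $\|f_\infty\|_2\le C$.

The irregular slices have measure at most $C\epsilon^2R^d$. By (5.2), $h=o(R)$ uniformly, and each slice contributes $o(R)$ to the integral below. Together with the bound on regular slices, this gives
$$\int_{Q_R}(u-q_h)^2=o(\epsilon^2R^n).\tag{5.3}$$

**Step 2: an estimate away from the interface.** For every $N$,
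$$\|u-q\|_{H^N(Q_{9R}\cap\{|t|>R\})}\le C\epsilon R^{(d-1)/2}.\tag{5.4}$$
To prove this, put $\phi=u-q$. Let $\eta$ be a cutoff at scale $R$, equal to $1$ on this region and supported in $Q_{10R}\cap\{|t|>R/2\}$. Then
$$(A+V)(\eta\phi)=[A,\eta]\phi,\qquad V=\int_0^1W''(q+s\phi)\,ds .$$
By (5.2), $V\ge c>0$ on $\operatorname{supp}\eta$. Testing with $\eta\phi$ and bootstrapping gives $\|\eta\phi\|_{H^N}\le C\|[A,\eta]\phi\|_{H^N}$.

By Lemma 2.1, every Sobolev norm of $\phi$ on $Q_{11R}\cap\{|t|>R/4\}$ is at most $C\epsilon R^{n/2}$. Apply (F3) to the part of $\phi$ localized there, and (F1) to the rest. This gives $\|[A,\eta]\phi\|_{H^N}\le C\epsilon R^{n/2-1}$, which proves (5.4).

**Step 3: $f_\infty$ is harmonic.** Let $\zeta(y)=\zeta_0(y/R)$ with $\zeta_0\in C_c^\infty(\{|y|<1\})$. Call a quantity *negligible* if it is $o(\epsilon R^{d-1})$. Since
$$\int\nabla h\cdot\nabla\zeta=-\epsilon R^{d-1}\int f\Delta\zeta_0,$$
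we must show that the left side is negligible. Lemma 2.2 on slices and (4.5) give
$$\|\partial_t(v-q)\|_{H^{r-1}}\le CR^{d/2},\qquad\|\nabla'v\|_{H^{r-1}}\le C\epsilon R^{d/2}.\tag{5.5}$$

*(i) Put $\mathcal R=Av+W'(v)$. The integral $I=\int\mathcal R\,\zeta\,\partial_tv$ is negligible.*

On $\{|y|<R,\ |t|<2R\}$ we have $\mathcal R=A(v-u)$, so $|\mathcal R|\le C\epsilon R^{1/2-\kappa}$ by (F1). By (5.5), this region contributes $O(\epsilon R^{d+1-\kappa})$. That is negligible because $\kappa>2$.

On $\{|y|<R,\ |t|>2R\}$, write $\mathcal R=A(v-q)+W'(v)-W'(q)$. Proposition 4.2, (5.4) and (F1) bound the $L^2$-norms of $\mathcal R$ and $\partial_t(v-q)$ on this region by $C\epsilon R^{(d-1)/2}$. By Lemma 2.3(c), the norm of $q'$ there is at most $CR^{d/2-1}$. The contribution is $O(\epsilon^2R^{d-1}+\epsilon R^{d-3/2})$.

*(ii) Reduction to a flux.* The one-dimensional part of $I$ vanishes on each slice, by translation invariance of $F$. With $\Psi=\nabla\zeta\,\partial_tv$, what remains is
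$$I=\langle B\nabla'v,\Psi\rangle+\tfrac12\langle[B\partial_t,\zeta]\nabla'v,\nabla'v\rangle .$$
We have $|\nabla_{\xi'}(\tau B)|\le C\langle\xi\rangle^{2r-2}$. By (F3) and (5.5), the commutator term is $O(\epsilon^2R^{d-1})$.

*(iii) Replacement of $B$ by $B_0=B(0,\tau)$.* If $r=1$, then $B=B_0$. Otherwise $|B-B_0|\le C|\xi'|^\gamma\langle\xi\rangle^{2r-2-\gamma}$, with $\gamma=\min(1,r-1)$. By (5.5),
$$\|\Psi\|_{H^{r-1}}\le CR^{d/2-1},\qquad\|\nabla'\Psi\|_{H^{r-2}}\le C(\epsilon+R^{-1})R^{d/2-1}.$$
Hölder's inequality in frequency gives
$$|\langle(B-B_0)\nabla'v,\Psi\rangle|\le C(\epsilon+R^{-1})^\gamma\epsilon R^{d-1}.$$

The operator $B_0$ acts on slices. By (4.6), replacing $\partial_tv$ by $q_h'$ costs $O(\epsilon^2R^{d-1})$. Hence
$$J(\psi):=\int\nabla\zeta\cdot\langle\nabla'v,\psi(\cdot-h)\rangle_{L^2(\mathbb R)}\,dy$$
is negligible for $\psi=B_0q'$.

*(iv) Evaluation of $J$.* First let $\psi\in C_c^\infty(\mathbb R)$. Put
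$$\mu=\langle v-q_h,\psi(\cdot-h)\rangle,\qquad\mu_1=\langle v-q_h,\psi'(\cdot-h)\rangle .$$
Differentiating $\mu$ gives
$$\langle\nabla'v,\psi(\cdot-h)\rangle=-\langle q',\psi\rangle\nabla h+\nabla\mu+\mu_1\nabla h .$$
By Lemma 4.1, $|\mu|+|\mu_1|\le C_\psi\min(1,\sqrt{\tilde e})$. Therefore $\int\mu\Delta\zeta=O(\epsilon R^{d-2})$, and $|\mu_1\nabla h|\le C_\psi(\tilde e+\Phi(\nabla h))$. It follows that
$$J(\psi)+\langle q',\psi\rangle\int\nabla h\cdot\nabla\zeta\quad\text{is negligible.}$$
Both terms are bounded by $C\|\psi\|_2\,\epsilon R^{d-1}$, so the conclusion extends to all $\psi\in L^2$. Take $\psi=B_0q'$. Since $\langle q',B_0q'\rangle>0$, Step 3 is proved.

**Step 4: tilting.** Let $l$ be the affine Taylor polynomial of $f_\infty$ at $0$. Its coefficients are bounded, and $|f_\infty-l|\le C|y|^2$ for $|y|<\frac12$. Put
$$a(y)=\epsilon R\,l(y/R),\qquad\ell'=\frac{t-a(y)}{\sqrt{1+|\nabla a|^2}} .$$
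Since $tq'\in L^2$, we have $\int(q(\ell')-q_a)^2dt\le C\epsilon^4$ on each slice. Also $(1+|\ell'|)\omega_{\theta R}\le CR(1+|y|/R)^{-n-1}$. So this difference contributes $o(\epsilon^2)$ to (5.1), and it suffices to estimate
$$(\theta R)^{-n-1}\int(u-q_a)^2(1+|t-a|)\,\omega_{\theta R}.$$

By (5.3) and (2.2), the part over $Q_{R/2}$ is at most
$$o(\epsilon^2)+C\epsilon^2\theta^{-n-1}\int_{|y|<1/2}|f-l|^2(1+|y|/\theta)^{-n-2}dy .$$
Since $f\to f_\infty$ in $L^2$, this is at most
$$o(\epsilon^2)+C\epsilon^2\theta\int_{|y|<1/2}|y|^{2-n}dy\le(C\theta+o(1))\epsilon^2 .$$

Outside $Q_{R/2}$ we have $\omega_{\theta R}\le C\theta^{n+2}\omega_R$. Using (2.2), and treating $|t|<|a|$ and $|t|\ge|a|$ separately, we find
$$\int(u-q_a)^2(1+|t-a|)\,\omega_R\le C\epsilon^2R^{n+1}+C\int a(y)^2\omega_R(y,0)\,dy\le C\epsilon^2R^{n+1}.$$
So the outer part is at most $C\theta\epsilon^2$. This proves (5.1). ∎

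*Proof of Theorem B.* Suppose first that $u^1$ has no zero. Then every blow-down about any point is constant, and Theorem A gives $u\equiv\pm1$.

Otherwise, translate so that $u^1(0)=0$. By Theorem A, every blow-down $\Omega$ minimizes perimeter and has $0\in\partial\Omega$. For $n\le7$, a perimeter minimizer in $\mathbb R^n$ with nonempty boundary is a half-space [12, Chapter 17]. Under either hypothesis, therefore, there are $R_k\to\infty$ and $\nu$ with $u(R_kx)\to\operatorname{sgn}(\nu\cdot x)$. By dominated convergence, $\mathbf H(R_k,\nu\cdot x)\to0$.

Iterating Proposition 5.1 gives radii $\rho_k\in[\theta R_0,R_0]$ and functions $\ell_k$ with $\mathbf H(\rho_k,\ell_k)\to0$. Thus $q(\ell_k)\to u$ in $L^2_{\rm loc}(\mathbb R^n)$. The numbers $\ell_k(0)$ are bounded, since $u\not\equiv\pm1$. A subsequence gives $u=q(\ell)$. ∎

## 6. The fourth-order profile: proof of Theorem C(1)

We use cut-and-paste arguments as in [18], and take $q$ as independent variable as in [17]. An optimal profile solves $q''''-\beta q''+q^3-q=0$ and has zero Hamiltonian:
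$$q'q'''-\tfrac12q''^2-\tfrac\beta2q'^2+W(q)=0.\tag{6.1}$$

**Step 1: oddness.** Translate so that $q(0)=0$. The profiles $q(t)$ and $-q(-t)$ agree to first order at $0$. Their two concatenations have total energy $2m$, so both are optimal and solve the ODE. Hence $q$ is odd about each of its zeros.

Two zeros would make $q$ periodic. So $q>0$ on $(0,\infty)$, $q''(0)=0$, and $q'(0)>0$ by (6.1). Multiplying the equation by $q-1$ and integrating gives, for $t\geq0$,
$$\big[(q'''-\beta q')(q-1)-q'q''\big](t)=\int_t^\infty q''^2+\beta q'^2+q(q+1)(q-1)^2>0.\tag{6.2}$$

**Step 2: critical points.** The value $1$ is not critical, since otherwise the tail could be replaced by the constant $1$. By (6.1), all critical points are then nondegenerate.

Suppose $0<t_1<t_2$ are critical points with $q(t_1)-1=\theta(q(t_2)-1)$ and $|\theta|\le1$. Then the inequality
$$W(1+\theta(q-1))\le W(q)\quad\text{on }[t_2,\infty)\tag{6.3}$$
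must fail. Otherwise, replacing $q$ on $[t_1,\infty)$ by $1+\theta(q(\cdot+t_2-t_1)-1)$ would lower the energy.

Suppose there is a first positive critical point $t_1$, and put $M=q(t_1)$. It is a local maximum. If $M<1$, a later and lower minimum would satisfy (6.3) with $0<\theta<1$. So $M>1$.

Let $c=\inf_{t\ge t_1}q$. We claim that
$$1-c^2<M^2-1.\tag{6.4}$$
If not, $c<1$ is attained at some $t_2$, and $\vartheta=\frac{M-1}{1-c}\le\frac{1+c}{1+M}<1$. For $z\ge c$, the number $z^*=1-\vartheta(z-1)$ is at most $M$ and satisfies $\vartheta|1+z^*|\le1+z$. Thus $W(z^*)\le W(z)$. This is (6.3) with $\theta=-\vartheta$, a contradiction.

If $q$ has no critical point, put $M=1$.

**Step 3: the first monotone arc.** Regard $Y=q'^2>0$ and $Z=-q''$ as functions of $s=q\in[0,M)$. With $\varrho(s)=|1-s^2|/\sqrt2$, identity (6.1) gives
$$Y'=-2Z,\qquad Z'=\frac{\varrho^2-Z^2}{2Y}-\frac\beta2,\qquad Z(0)=0.\tag{6.5}$$
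Put $s_0=1/\sqrt3$. We prove that
$$|Z|<\varrho\ \text{ on }[0,s_0],\qquad\text{and }q\text{ stays above }s_0\text{ after first reaching it.}\tag{6.6}$$

At a zero in $(0,1)$, the function $Z+\varrho$ has negative derivative, so it would remain negative up to $s=1$. Then $q$ would reach $1$ with $q'>0$ and $q''\ge0$, contradicting (6.2). Hence $Z>-\varrho$ on $[0,1)$.

Let $s_*$ be the first zero of $Z-\varrho$ in $(0,1)$, if there is one. On $(0,1)$,
$$(Z-\varrho)'=-\frac{Z+\varrho}{2Y}(Z-\varrho)+\sqrt2s-\frac\beta2 .$$
The forcing term is nonnegative at $s_*$ and increasing. So $Z\ge\varrho$ on $[s_*,1)$.

Suppose $s_*\le s_0$. Then
$$Z(s_*)\ge\frac{\sqrt2}3>0.47,\qquad Y(s_*)\ge2\int_{s_0}^1\varrho=\sqrt2\Big(\frac23-\frac8{9\sqrt3}\Big)>\frac15 .$$
On the maximal interval ending at $s_*$ where $Z>0$, we have $Y>\frac15$ and hence $Z'\le\frac54$. Thus $\int_0^{s_*}Z^2\ge\frac4{15}(0.47)^3$. Integrating $(YZ)'\le\frac14-\frac52Z^2$ gives
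$$0.094<(YZ)(s_*)\le\frac{s_0}4-\frac23(0.47)^3<0.076,$$
a contradiction. This proves the first part of (6.6).

For the second part we may assume $M>1$. By (6.2), $Z(1)>0$, so $s_*\in(s_0,1)$ exists. Also $q'''(t_1)>0$ by (6.2), so (6.1) gives $Z>\varrho$ just below $M$. Every zero of $Z-\varrho$ in $(1,M)$ has negative derivative, so there is no such zero.

Hence $Z\ge\varrho$, and so $Z'\le0$, on $[s_*,M)$. It follows that
$$\varrho(M)=Z(M)\le Z(s_*)=\varrho(s_*)<\varrho(s_0).$$
This means $M^2-1<\frac23$. By (6.4), $c>s_0$.

**Step 4: uniqueness.** Let $q_1\neq q_2$ be odd optimal profiles. By (6.1), the slope at $0$ determines the Cauchy data, so we may assume $Y_1(0)>Y_2(0)$. The differences $\alpha_1=Y_1-Y_2$ and $\alpha_2=Z_2-Z_1$ satisfy
$$\alpha_1'=2\alpha_2,\qquad\alpha_2'=\frac{\varrho^2-Z_2^2}{2Y_1Y_2}\alpha_1-\frac{Z_1+Z_2}{2Y_1}\alpha_2 .\tag{6.7}$$
By (6.6), this system is cooperative on $[0,s_0]$. So $\alpha_1(s_0)>0$ and $\alpha_2(s_0)\ge0$.

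Translate both profiles so that they equal $s_0$ at $t=0$, and let $\phi=q_1-q_2$. Then $\phi(0)=0$, $\phi'(0)>0$ and $\phi''(0)\ge0$. Moreover $\phi''''-\beta\phi''+V\phi=0$, where $V=q_1^2+q_1q_2+q_2^2-1>0$ on $(0,\infty)$ by (6.6). Hence
$$0=\phi'(0)\phi''(0)+\int_0^\infty\phi''^2+\beta\phi'^2+V\phi^2>0,\tag{6.8}$$
a contradiction.

**Step 5: nondegeneracy.** The kernel of $\mathcal L$ splits into even and odd parts.

Let $\psi$ be an even element. After subtracting a multiple of $q'$, we have $\psi(0)=\psi'(0)=0$. Then $\psi1_{t>0}\in H^2$ annihilates the nonnegative quadratic form of $\mathcal L$. It therefore solves the linear ODE, and so it vanishes.

Let $\psi\neq0$ be an odd element. The linearization of (6.1) holds for $\psi$, because it is constant in $t$ and vanishes at infinity. It determines $\psi'''(0)$ from $\psi'(0)$. After normalization, $\psi$ is thus the derivative, with respect to $q'(0)$, of the family of odd solutions satisfying (6.1).

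The corresponding variations of $Y$ and $-Z$ solve (6.7) with $q_1=q_2=q$. Choose $\phi=\psi-c_1q'$ to vanish at the point where $q=s_0$. At that point the two variations equal $2q'\phi'$ and $\phi''$. So $\phi'>0$ and $\phi''\ge0$ there, and (6.8) with $V=3q^2-1$ again gives a contradiction. ∎

## 7. Stability and genericity of (U)

*Proof of Theorem C(3).* Let $r_k\to r$ and $P_k\to0$, and let $q_k$ be optimal for the perturbed energies $F_k$. Then $F_k(q_k)\le F_k(q)\to m$. By Lemma 2.2 and the equation, $q_k'$ is bounded in every $H^N$.

By (2.1), $q_k'$ is the sum of a function bounded in $L^1$ and the derivative of a function bounded in $L^2$. So its Fourier transform does not concentrate at $0$. Hence $F(q_k)-F_k(q_k)\to0$. By Lemma 2.3(b), we can translate so that $q_k-q\to0$ in every $H^N$ and $q_k-q\perp q'$.

Suppose (U) fails for every $k$. Normalizing either a difference of two such profiles or a kernel element gives $\phi_k\perp q'$ with $\|\phi_k\|_2=1$ and $(A_k+V_k)\phi_k=0$. Here $V_k\to W''(q)$ in every $C^N$. Then $\phi_k$ is bounded in every $H^N$, and $\langle\mathcal L\phi_k,\phi_k\rangle\to0$. This contradicts coercivity. ∎

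*Proof of Theorem C(2).* Choose $P_i\ge0$ with dense span in $\mathcal P$. Scale them so that, for $\lambda\in(0,1)^{\mathbb N}$, the series $\sum\lambda_iP_i$ converges uniformly in $\lambda$ and lies in a prescribed neighbourhood of $0$. We show that $W_\lambda=W+\sum\lambda_iP_i$ satisfies (U) for almost every $\lambda$ in the product measure.

A **bad datum** over $\lambda$ is one of the following:

- a pair $(q,\tilde q)$ of optimal profiles that are not translates of each other;
- a pair $(q,\psi)$ with $q$ optimal and $\psi\in\ker\mathcal L\setminus\mathbb Rq'$.

For integers $j\geq0$, put
$$J_{j,g}(v)=\int g(v)|v'|^{-2rj}dt .$$
In the two cases respectively, define
$$D_j(g)=J_{j,g}(q)-J_{j,g}(\tilde q),\qquad D_j(g)=dJ_{j,g}(q)\psi .$$
For $j\ge1$ we take $g\in C_c^\infty(I)$, where $I$ is an interval with rational endpoints and $\bar I\subset(-\frac12,\frac12)$ consists of regular values of the profiles. Such intervals exist by Sard's theorem.

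**Step 1: for almost every $\lambda$, every bad datum has $D_0\equiv0$.** We use concavity, as in Mañé [15]. The minimum $m(\lambda)$ is concave in each $\lambda_i$, hence twice differentiable in it almost everywhere. So for almost every $\lambda$ and all $i$, changing $\lambda_i$ by a small $s$ gives a minimum of at least $m(\lambda)+c_is-C_is^2$.

Test this with $q+\tau s\psi$, where $\psi\in\ker\mathcal L$. At first order we get $J_{0,P_i}(q)=c_i$ for every optimal $q$. At second order we get $\tau\,dJ_{0,P_i}(q)\psi\ge-C_i$ for all $\tau\in\mathbb R$. Thus $D_0(P_i)=0$ for all $i$.

**Step 2: every bad datum has $D_j\not\equiv0$ for some $I$ and $j$.** We need unique continuation: a bounded smooth solution of $Aw+Vw=0$ on $\mathbb R$ that vanishes near $0$ is zero. For integer $r$ this is ODE uniqueness. Otherwise, differentiating $Aw=0$ at $0$ gives
$$\int w(t)|t|^{-1-2r}t^{-k}dt=0\quad\text{for all }k\ge0,$$
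and the Weierstrass theorem in the variable $1/t$ gives $w=0$.

Over $I$, the profiles have finitely many inverse branches $t_l(s)$, with speeds $v_l(s)=1/|t_l'(s)|$. Suppose two speeds agree on an interval. Then the two arcs differ by a translation or a reflection in $t$, and by unique continuation so do the whole profiles. Reflection is excluded by the limits at infinity. Translation is excluded because profiles are not periodic and $\tilde q$ is not a translate of $q$. After shrinking $I$, the speeds are therefore pairwise distinct at every level.

A change of variables gives, in the two cases,
$$D_j(g)=\int g\sum_l\pm v_l^{-1-2rj}ds,\qquad D_j(g)=-(1+2rj)\int g\sum_lv_l^{-1-2rj}\Big(\frac\psi{q'}\Big)'(t_l)\,ds .$$
If all $D_j$ vanished, Vandermonde's determinant would force every coefficient to vanish. This is impossible in the first case. In the second case it makes $\psi$ a multiple of $q'$ on an interval, hence everywhere, which is also impossible.

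Let $\mathcal Z_{I,j}$ be the set of bad data, together with their parameters $\lambda$, for which $D_j\equiv0$ and $D_{j+1}\not\equiv0$ on $I$. By Steps 1 and 2, it suffices to show that each $\mathcal Z_{I,j}$ projects to a null set of $\lambda$. By separability, it suffices to do this near one of its points, over $\lambda^0$ say.

**Step 3: finite-dimensional reduction.** Let $\Pi$ be the orthogonal projection onto the finite-dimensional space $\ker\mathcal L$. Since $\mathcal L+\Pi$ is invertible, the equation
$$Av+W_\lambda'(v)+\Pi(v-q)=z,\qquad z\in\ker\mathcal L,$$
has a locally unique solution $v(\lambda,z)$, depending smoothly on $z$ and on the potential.

This family contains all nearby optimal profiles, and their kernel elements are $z$-derivatives of $v$. Do the same near $\tilde q$ in the first case. Nearby bad data are then parametrized by $\lambda$ and a finite-dimensional variable $\mathbf z$. The derivative of $v$ in the direction $P\in\mathcal P$ is
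$$\dot v=-(A+W_\lambda''(v)+\Pi)^{-1}P'(v).$$

Let $\mathcal B(g,P)$ be the derivative of $D_j(g)$ in the direction $P$, at the base point and with $\mathbf z$ fixed. We show in Step 4 that this bilinear form has infinite rank.

Granting this, choose $k>\dim\mathbf z$ functions $g$ and $k$ of the $P_i$ on which $\mathcal B$ is an invertible matrix. Fix the other coordinates of $\lambda$. The $k$ equations $D_j(g)=0$ then define locally a $C^1$ manifold of dimension $\dim\mathbf z$. Its projection to the $k$ chosen coordinates is null. Fubini's theorem finishes the proof.

**Step 4: infinite rank.** Choose a real $g\in C_c^\infty(I)$ with $D_{j+1}(g^2)\ne0$. Complexify $\mathcal B$, and put $P_N(s)=g(s)e^{iNs}$ and $g_N(s)=g(s)e^{-iNs}$.

For $a\in C_c^\infty(\{v'\ne0\})$, the standard expansion of a pseudodifferential operator on an oscillating function [13] gives
$$(A+W_\lambda''(v)+\Pi)(e^{iNv}a)=N^{2r}e^{iNv}\big(|v'|^{2r}a+N^{-\gamma}a_N\big)+O(N^{-\infty}).$$
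Here $\gamma=\min(1,2r-2)>0$, and $a_N$ is bounded in $C^\infty$ and supported in $\operatorname{supp}a$. The projection $\Pi$ and the low frequencies contribute only to the remainder. All bounds also hold for $z$-derivatives.

Iterating this expansion solves the equation for $\dot v$, with $P=P_N$, to any order:
$$\dot v=-iN^{1-2r}e^{iNv}\big(g(v)|v'|^{-2r}+O(N^{-\gamma})\big)+O(N^{-\infty}).$$
Integration by parts gives
$$dJ_{j,g_N}(v)w=-iN(1+2rj)\int e^{-iNv}\big(g(v)|v'|^{-2rj}+O(N^{-1})\big)w\,dt,$$
with an amplitude of fixed compact support. The phases cancel when $w=\dot v$, so
$$dJ_{j,g_N}(v)\dot v=-(1+2rj)N^{2-2r}\big(J_{j+1,g^2}(v)+o(1)\big)$$
in $C^1$ with respect to $z$. Subtracting the formulas for the two profiles, or differentiating in $z$, we obtain
$$\mathcal B(g_N,P_N)=-(1+2rj)N^{2-2r}\big(D_{j+1}(g^2)+o(1)\big).\tag{7.1}$$

If $\mathcal B$ had finite rank, it would be a finite sum $\sum_l\mathcal B(g,P^l)\,c_l(P)$ with continuous functionals $c_l$. Each $\mathcal B(\cdot,P^l)$ has a smooth density on $I$, by the formulas of Step 2. Each $c_l(P_N)$ grows at most polynomially. Then $\mathcal B(g_N,P_N)=O(N^{-\infty})$, contradicting (7.1). ∎

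## 8. Proof of Corollary D

We show that $u$ is a minimizer, by a calibration in the spirit of [2, 7]. Note that $|u|<1$. For $\beta\ge\sqrt8$, the operator $A+2$ is a product of two operators $-\Delta+c_i$ with $c_i>0$. So its inverse has a positive kernel $G_2$.

Let $N(z)=3z-z^3$ on $[-1,1]$, extended by constants. Then $u=G_2*N(u)$. Given $\phi\in C_c^\infty$, put $\delta=N(u+\phi)-N(u)$. We have $W'(z)=2z-N(z)$ on $[-1,1]$, and $W(z)\ge(|z|-1)^2$ outside. Hence
$$\mathcal D(u;\phi)\ge\tfrac12\langle(A+2)\phi,\phi\rangle-\langle\delta,\phi\rangle+T\ge T-\tfrac12\langle G_2*\delta,\delta\rangle,$$
where $T=\int\!\int_u^{u+\phi}(z-u)\,dN(z)\,dx$.

The function $s_\lambda(x)=N(u(x+\lambda e_n))$ increases in $\lambda$ from $-2$ to $2$. Write $N(u+\phi)(x)=s_{\tau(x)}(x)$, with $\tau(x)\in[-\infty,\infty]$. Since $u(\cdot+\lambda e_n)-u=G_2*(s_\lambda-s_0)$,
$$T=\iint G_2(x-x')\int_0^{\tau(x)}\!\!\int_0^\lambda\dot s_\lambda(x)\,\dot s_\mu(x')\,d\mu\,d\lambda\,dx\,dx' .$$
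Symmetrize in $x$ and $x'$. If $\tau(x)$ and $\tau(x')$ have the same sign, the two triangles of integration cover the rectangle whose integral is $\delta(x)\delta(x')$. Otherwise $\delta(x)\delta(x')\le0$. Thus $T\ge\frac12\langle G_2*\delta,\delta\rangle$, and $u$ is a minimizer.

Since $u$ has a zero, Theorem A shows that any blow-down $\Omega$ minimizes perimeter and has nonempty boundary. It also satisfies $\Omega+\lambda e_n\subset\Omega$ for $\lambda>0$. For $n\le8$ such a set is a half-space; this is the form of the Bernstein theorem used in [20], see [12, Chapter 17]. Theorems B and C(1) conclude the proof. ∎
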